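\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=blue,urlcolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ddbar}{\mathrm{i}\partial\bar{\partial}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[\'Etale parametrization of rationally connected manifolds]{\'Etale parametrization of rationally connected manifolds by $\CC^n$}
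\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every rationally connected projective manifold of dimension $n\geq2$ is the image of a locally biholomorphic map from $\CC^n$ whose fibres have uniformly bounded cardinality and whose characteristic function is bounded by a power of $\log r$. Among compact K\"ahler manifolds, the existence of such a map is equivalent to rational connectedness, and hence to uniform RC-positivity of the tangent bundle. This gives a transcendental form of the unirationality that Yau asked about for positive holomorphic sectional curvature, and it answers a question of Forstneri\v{c} for rationally connected manifolds. The construction needs only very free rational curves and also applies to non-K\"ahler manifolds.
\end{abstract}

\keywords{Rational connectedness, RC-positivity, locally biholomorphic maps, H\'enon maps.}
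\subjclass[2020]{14M22, 32H02, 32H30, 32Q10, 32Q56}

\maketitle

\section{Introduction}

A projective manifold is rationally connected when each pair of its points lies on a rational curve. This property can be read off from curvature. Recall that $TX$ is uniformly RC-positive if it has a Hermitian metric whose Chern curvature $R(u,\bar u,\cdot,\cdot)$ is positive definite for some tangent vector $u$ at each point. Yang \cite{Yan20} showed that a compact K\"ahler manifold with such a tangent bundle is projective and rationally connected, and Qing--Sun--Zhou \cite{QSZ26} proved the converse.

Yau \cite[Problem 67]{Yau93} asked for more than rational curves: is a compact K\"ahler manifold with positive holomorphic sectional curvature unirational? In other words, does positivity give a parametrization of the whole manifold by $n$ free variables? Rationally connected manifolds are not expected to be unirational in general (see \cite{CW23}). We show that they do have parametrizations by $\CC^n$ with finitely many sheets and very slow growth. Unlike a typical rational parametrization, these are defined everywhere, unramified and surjective.

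\begin{definition}
Let $(X,\omega)$ be a Hermitian manifold of dimension $n$, and let $F$ be a holomorphic map from an $n$-dimensional manifold to $X$.
\begin{enumerate}
\item $F$ is \emph{\'etale} if it is locally biholomorphic.
\item $F$ has \emph{finite valence} if $\sup_{p\in X}\#F^{-1}(p)<\infty$.
\item If the source is $\CC^n$, the \emph{characteristic function} of $F$ is
$$T_F(r)=\int_1^r\frac{dt}{t^{2n-1}}\int_{\|\xi\|<t}F^*\omega\wedge(\ddbar\|\xi\|^2)^{n-1},$$
and its \emph{order} is $\limsup_{r\to\infty}\log T_F(r)/\log r$.
\end{enumerate}
\end{definition}

Campana--Winkelmann \cite{CW23} constructed dense entire curves of order zero in rationally connected manifolds. Recently Du--Guo--Xie \cite{DGX26} proved that these manifolds are Oka (see also \cite{ADGWX26}). By a theorem of Forstneri\v{c} \cite{For17}, every connected Oka manifold is a holomorphic image of $\CC^n$. His construction controls neither the ramification nor the number of sheets, and he raised the following question.

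\begin{problem}[{\cite[Section 1]{For17}}]\label{prob}
Is every connected Oka manifold of dimension $n$ the image of a locally biholomorphic map from $\CC^n$?
\end{problem}

Our main result solves Problem~\ref{prob} for all rationally connected manifolds of dimension at least two, with control of both the fibres and the growth.

\begin{theorem}[=Theorem~\ref{thm:main'}]\label{thm:main}
Let $X$ be a rationally connected projective manifold of dimension $n\geq2$. There is a surjective \'etale map $F:\CC^n\to X$ of finite valence such that
$$T_F(r)=O\big((\log r)^N\big),$$
where $N$ depends only on $n$.
\end{theorem}

The theorem applies, for instance, to every smooth quartic threefold and to every smooth conic bundle over $\PP^2$. It cannot follow from the Oka property alone, since finite valence is impossible on tori and $K3$ surfaces (Example~\ref{ex}).

\medskip
\textit{Remark}. Forn{\ae}ss--Stout \cite{FS77} showed that every connected complex manifold is the image of a polydisc under an \'etale map of finite valence. Theorem~\ref{thm:main} replaces the polydisc by $\CC^n$ when the target is rationally connected. For the target $\CC^n$, surjective \'etale maps from parallelizable Stein manifolds, with infinite fibres, were recently obtained in \cite[Corollary 7.1]{Imm26}.

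\medskip
\textit{Remark}. We do not decide Yau's algebraic question. A map $F$ as above with $T_F(r)=O(\log r)$ would be rational, so the exponent $N$ is what separates Theorem~\ref{thm:main} from unirationality. Our bound on the valence depends on $X$.

\medskip
In the opposite direction, following work of Kodaira \cite{Kod71} and Noguchi--Winkelmann \cite{NW12}, Campana--Winkelmann \cite{CW16} proved that slowly growing maps from $\CC^n$ force rational connectedness. Combined with these results, Theorem~\ref{thm:main} gives the following list.

\begin{theorem}[=Theorem~\ref{thm:equiv'}]\label{thm:equiv}
For a compact connected K\"ahler manifold $X$ of dimension $n\geq2$, the following are equivalent:
\begin{enumerate}
\item $X$ is projective and rationally connected.
\item $TX$ is uniformly RC-positive.
\item There is a surjective \'etale map $\CC^n\to X$ of finite valence and order zero.
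\item There is a meromorphic map $\CC^n\dashrightarrow X$ of generic rank $n$ and order less than two.
\end{enumerate}
In particular, \textup{(3)} holds if $X$ has a K\"ahler metric of positive holomorphic sectional curvature.
\end{theorem}

Theorem~\ref{thm:main} comes from a statement that involves neither compactness nor a K\"ahler metric. A holomorphic map $f:\PP^1\to X$ is a \emph{very free curve} if $f^*TX$ is ample.

\begin{theorem}[=Theorem~\ref{thm:general'}]\label{thm:general}
Let $X$ be a complex manifold of dimension $n\geq2$ in which any two distinct points lie on a very free curve. Every compact subset of $X$ is contained in the image of an \'etale map $F:\CC^n\to X$ of finite valence with $T_F(r)=O((\log r)^N)$, where $N$ depends only on $n$.
\end{theorem}

The proof uses no Oka theory. Its basic object is an \'etale map from $\CC\times(\text{polydisc})$ which, near infinity, extends to a cone. Such a cylinder can be pulled back by a H\'enon-type automorphism and repaired with a smaller error. Iteration produces an \'etale map from $\CC^n$ covering a fixed proportion of the base of the cylinder. We use this twice. The first use gives a single chart $\CC^n\to X$. Inside this chart we join the ends of finitely many cylinders that cover the compact set, and the second use is applied to the joined cylinder.

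The iteration is modelled on the classical construction of Fatou--Bieberbach domains as attracting basins, with shift-like maps that vary from step to step \cite{RR88,BP98,Wol05}. The joining step is inspired by the comb smoothing of Koll\'ar--Miyaoka--Mori \cite{KMM92} and its use in \cite{CW23}. The repairs use an elementary version of Forstneri\v{c}'s splitting lemma \cite{For03}.

Section~\ref{sec:pre} contains the preliminaries and some examples. In Section~\ref{sec:cyl} we construct entire maps from cylinders, and in Section~\ref{sec:curve} we construct cylinders from very free curves. Section~\ref{sec:join} joins the cylinders and proves the three theorems.

\section{Preliminaries and examples}\label{sec:pre}

Throughout, $n\geq2$ and $X$ is an $n$-dimensional complex manifold with a Hermitian form $\omega$. Points of $\CC^n$ are written $\xi=(z,w)$ with $z\in\CC$ and $w=(w_1,\dots,w_{n-1})$. We use $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the Euclidean norm. The open balls of radius $r$ about $0$ for $|\cdot|$ in $\CC$, $\CC^{n-1}$ and $\CC^n$ are $D_r$, $\Delta_r$ and $P_r$, and $\Delta=\Delta_1$. We also put
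$$V_R=\{(z,w)~|~|z|>R,\ |w|<|z|\}.$$

\subsection{Growth}

\begin{definition}
Let $\Omega\subset\CC^n$ be open and $N\geq1$. A holomorphic map $f:\Omega\to X$ has \emph{logarithmic type $N$} if there are a continuous function $u$ on $\Omega$ and a constant $C$ with
$$\ddbar u\geq f^*\omega\quad\text{and}\quad u(\xi)\leq C\big(\log(3+|\xi|)\big)^N.$$
\end{definition}

This property is preserved when $f$ is composed on the right with a holomorphic map of polynomial growth. If $\Omega=\CC^n$, Jensen's formula bounds $T_f(r)$ by a constant times the difference of the means of $u$ on the spheres of radii $r$ and $1$. Hence $T_f(r)=O((\log r)^N)$.

\subsection{Gluing}

\begin{lemma}\label{lem:pert}
Let $U\subset\CC^n$ be open and let $h:U\to\CC^n$ be holomorphic with $|h|\leq\delta$.
\begin{enumerate}
\item If $\sigma>4\delta$, then $\id+h$ is injective and \'etale on $\{\xi~|~\xi+P_\sigma\subset U\}$.
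\item If $\xi+\overline{P_\delta}\subset U$, then $\xi\in(\id+h)(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\xi+P_\sigma\subset U$, Cauchy's estimate shows that $dh$ has norm at most $2\delta/\sigma<1/2$ on $\xi+P_{\sigma/2}$. Two points with the same image are at distance at most $2\delta<\sigma/2$. This gives (1). For (2), apply Brouwer's theorem to $\xi'\mapsto\xi-h(\xi')$ on $\xi+\overline{P_\delta}$.
\end{proof}

Given $x_1,\dots,x_m\in\CC$ with mutual distances at least $10$, write $\varrho(z)=\min_i|z-x_i|$. When $m=1$ we always take $x_1=0$.

\begin{lemma}\label{lem:split}
There are constants $\theta_m,C_m>0$, depending only on $m$, with the following property. Let $\gamma:\{3/2<\varrho<9/2\}\times\Delta_{3/2}\to\CC^n$ be holomorphic with $|\gamma-\id|\leq\varepsilon\leq\theta_m$. Then there are holomorphic maps
$$\alpha:\{\varrho<4\}\times\Delta_{5/4}\to\CC^n,\qquad\beta:\{\varrho>7/4\}\times\Delta_{5/4}\to\CC^n$$
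such that:
\begin{enumerate}
\item $\gamma\circ\alpha=\beta$ on their common domain;
\item $|\alpha-\id|\leq C_m\varepsilon$ and $|\beta-\id|\leq C_m\varepsilon/\varrho$;
\item $\alpha$ and $\beta$ are injective and \'etale on $\{\varrho<15/4\}\times\Delta$ and $\{\varrho>2\}\times\Delta$ respectively;
\item if $\gamma$ is the identity on $\{w=0\}$, then so are $\alpha$ and $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the Banach space of bounded holomorphic maps from $\{7/4<\varrho<4\}\times\Delta_{5/4}$ to $\CC^n$. For $g\in\mathcal B$, split the Laurent series on the $i$-th annulus as $g=g_i^++g_i^-$, where $g_i^-$ contains the negative powers of $z-x_i$. Cauchy's formula on the circle of radius $2$ bounds $g_i^-$ for $|z-x_i|\geq3$. On the circle of radius $7/2$ it bounds $g_i^+$ for $|z-x_i|\leq3$. Subtracting from $g$ in the remaining regions, we get
$$|g_i^+|\leq C\sup|g|,\qquad|g_i^-|\leq C\sup|g|/|z-x_i|$$
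with an absolute constant $C$. Put $Q_-g=\sum_ig_i^-$ and $Q_+g=g-Q_-g$. Then $Q_-g$ extends to $\{\varrho>7/4\}\times\Delta_{5/4}$ and $Q_+g$ extends to $\{\varrho<4\}\times\Delta_{5/4}$, with bounds depending only on $m$.

Let $c=\gamma-\id$. On the ball $\sup|g|\leq1/8$ of $\mathcal B$, the map $g\mapsto c\circ(\id+g)$ is bounded by $\varepsilon$ and is $8\varepsilon$-Lipschitz. For small $\theta_m$ the map
$$g\longmapsto-Q_+\big(c\circ(\id+g)\big)$$
is therefore a contraction of this ball. Let $g$ be its fixed point, and set $\alpha=\id+g$ and $\beta=\id+Q_-(c\circ\alpha)$. Then (1) and (2) hold, and (3) follows from Lemma~\ref{lem:pert} after decreasing $\theta_m$. In the situation of (4), the contraction preserves the closed set of those $g$ which vanish on $\{w=0\}$.
\end{proof}

Suppose that \'etale maps $\varphi_{\rm in}$ on $\{\varrho<9/2\}\times\Delta_{3/2}$ and $\varphi_{\rm out}$ on a domain containing $\{\varrho>3/2\}\times\Delta_{3/2}$ satisfy $\varphi_{\rm in}=\varphi_{\rm out}\circ\gamma$, with $\gamma$ as in the lemma. Then
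\begin{equation}\label{eq:glue}
\varphi=\begin{cases}\varphi_{\rm in}\circ\alpha&\text{on }\{\varrho<15/4\}\times\Delta,\\ \varphi_{\rm out}\circ\beta&\text{on }\{\varrho>2\}\times\Delta\end{cases}
\end{equation}
is an \'etale map on $\CC\times\Delta$. We say that it is obtained by \emph{gluing} $\varphi_{\rm in}$ to $\varphi_{\rm out}$.

\subsection{Very free curves}

On a rationally connected complex projective manifold, any two points lie on a very free curve (\cite{KMM92}, \cite[Chapter IV, Theorem 3.9]{Kol96}). We need a standard general position statement.

\begin{lemma}\label{lem:curve}
Let $p\neq p'$ lie on a very free curve in $X$, and let $\Pi\subset T_{p'}X$ be a hyperplane. There is a very free immersion $f:\PP^1\to X$ with $f(0)=p$ and $f(\infty)=p'$ whose tangent line at $\infty$ is not contained in $\Pi$.
\end{lemma}
\begin{proof}
Parametrize the given curve so that $0\mapsto p$ and $\infty\mapsto p'$, and compose with $z\mapsto z^3$. The resulting map $f$ has $H^1(\PP^1,f^*TX(-E))=0$ for every effective divisor $E$ of degree at most $4$. By Kodaira's theorem \cite{Kod62}, applied to the graph, the nearby maps with the same values at $0$ and $\infty$ form a manifold $H$ with tangent space $H^0(f^*TX(-0-\infty))$. After shrinking $H$, all its members have the same vanishing property and are very free.

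For each $z\in\PP^1$, taking the $1$-jet at $z$ is a submersion from $H$ to the space of $1$-jets, with the value prescribed if $z=0$ or $\infty$. So the condition $dg_z=0$ has codimension $n$ in $H$. The non-immersions thus form an analytic subset of codimension at least $n-1\geq1$. The condition that $dg_\infty$ takes values in $\Pi$ has codimension one. A general member of $H$ has the required properties.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex}
\textup{(1)} If a compact manifold $X$ has a nonzero holomorphic $n$-form, there is no \'etale map $\CC^n\to X$ of finite valence.

\textup{(2)} Theorem~\ref{thm:main} fails for $n=1$.

\textup{(3)} The implication \textup{(2)}$\Rightarrow$\textup{(3)} of Theorem~\ref{thm:equiv} fails without the K\"ahler assumption.
\end{example}
\begin{proof}
(1) This is Kodaira's argument \cite{Kod71}. The pull-back of the form would be a nonzero entire function, times $d\xi_1\wedge\dots\wedge d\xi_n$, that is square integrable on $\CC^n$. No such function exists. This covers tori and the Fermat quartic $K3$ surface, although the latter has RC-positive tangent bundle \cite[Section 2.2]{QSZ26} and is Oka \cite{OAI26}.

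(2) A map $\CC\to\PP^1$ of finite valence is rational by Picard's theorem. If it is \'etale on $\CC$, it has degree one by the Riemann--Hurwitz formula, so it omits a point.

(3) Inoue--Hirzebruch surfaces are Kato surfaces, so their tangent bundles are uniformly RC-positive \cite[Theorem 1.7]{QSZ26}. Their universal covers carry nonconstant negative plurisubharmonic functions (see \cite{FL14}). A surjective \'etale map from $\CC^2$ would lift to the universal cover, and such a function would be constant on the image of the lift. The function in question is pluriharmonic outside a curve, so this is impossible.
\end{proof}

\section{Entire maps from cylinders}\label{sec:cyl}

\begin{definition}
A \emph{cylinder} in $X$ is a pair of \'etale maps
$$\varphi:\CC\times\Delta\to X,\qquad\psi:V_R\to X$$
such that $\varphi=\psi\circ(\id+\eta)$ on $\{|z|>R'\}\times\Delta$ for some $R'$, where $\eta$ is holomorphic and $|z\eta|$ is bounded. We call $\psi$ the \emph{end} of the cylinder.
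\end{definition}

The aim of this section is the following result. It is essential that $\kappa$ does not depend on the cylinder.

\begin{theorem}\label{thm:engulf}
There are constants $\kappa\in(0,1)$ and $\nu\geq1$, depending only on $n$, with the following property. Let $(\varphi,\psi)$ be a cylinder in $X$ whose end has finite valence and logarithmic type $N$, and let $r>0$. Then there is an \'etale map $F:\CC^n\to X$ of finite valence and logarithmic type $\nu N$ with
$$\varphi(D_r\times\Delta_\kappa)\subset F(\CC^n).$$
\end{theorem}

\subsection{One step of the iteration}

In this subsection $Y$ is an $n$-dimensional complex manifold which need not be Hausdorff. No limit will be taken in $Y$.

A \emph{normalized cylinder of size $\varepsilon$} in $Y$ is a pair of injective holomorphic maps $\varphi:\CC\times\Delta\to Y$ and $\psi:V_1\to Y$ such that
\begin{enumerate}
\item[(a)] $\varphi=\psi\circ(\id+\eta)$ on $\{|z|>2\}\times\Delta$, where $\eta$ is holomorphic and $|\eta|\leq\varepsilon/|z|$;
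\item[(b)] if $\varphi(z,w)=\psi(z',w')$ and $|z'|>3$, then $|z|>2$.
\end{enumerate}
In the situation of (b), injectivity of $\psi$ gives $(z',w')=(z,w)+\eta(z,w)$.

For an integer $d\geq2$ and $\Lambda\geq20$, consider the polynomial automorphism
\begin{equation}\label{eq:H}
H(z,w)=\Big(\Lambda\big(z^d+\tfrac12w_{n-1}\big),\ \frac z5,\ \frac{w_1}5,\dots,\frac{w_{n-2}}5\Big).
\end{equation}
On $V_1$ its first component has modulus at least $\Lambda|z|^d/2$. Hence
\begin{equation}\label{eq:Hmaps}
H(V_1)\subset V_{10},\qquad H(D_{9/2}\times\Delta_{3/2})\subset\CC\times\Delta_{9/10}.
\end{equation}

\begin{lemma}\label{lem:step}
There are absolute constants $C_0\geq1$ and $\varepsilon_*\in(0,1/20)$ such that the following holds. Let $(\varphi,\psi)$ be a normalized cylinder of size $\varepsilon\leq\varepsilon_*$, and assume $\Lambda\geq C_0d$. Then $\varphi\circ H$ can be glued to $\psi'=\psi\circ H$ as in \eqref{eq:glue}, giving a map $\varphi'$. The pair $(\varphi',\psi')$ is a normalized cylinder of size
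$$\varepsilon'=C_0d\varepsilon/\Lambda,$$
and the maps used in the gluing satisfy $|\alpha-\id|\leq\varepsilon'$ and $|\beta-\id|\leq\varepsilon'/|z|$.
\end{lemma}
\begin{proof}
The set $\{3/2<|z|<9/2\}\times\Delta_{3/2}$ lies in $V_1$. On it we have $\varphi\circ H=\psi'\circ\gamma$, where $\gamma=H^{-1}\circ(\id+\eta)\circ H$. The inverse of $H$ is
$$H^{-1}(Z,W)=\big(5W_1,\dots,5W_{n-1},\ 2Z/\Lambda-2(5W_1)^d\big).$$
Put $e=\eta(H(z,w))$, so that $|e|\leq2\varepsilon/(\Lambda|z|^d)$. The first $n-1$ components of $\gamma-\id$ are at most $5|e|$. Since $5d|e|\leq1/2$, the last one is at most
$$2|e|+10d|e|\,(|z|+5|e|)^{d-1}\leq2|e|+20d|e||z|^{d-1}.$$
Thus $|\gamma-\id|\leq50d\varepsilon/\Lambda$. Lemma~\ref{lem:split} with $m=1$ applies for suitable $C_0$ and $\varepsilon_*$. It gives $\varphi'$, the bounds on $\alpha$ and $\beta$, and property (a) with $\eta'=\beta-\id$.

The map $\psi'$ is injective. To prove (b), suppose that $\varphi'(\xi)=\psi'(\xi')$ with $|z|\leq2$. Then $\varphi(H\alpha(\xi))=\psi(H\xi')$ and $H\xi'\in V_{10}$. By (b) for $(\varphi,\psi)$,
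$$H\xi'=H\alpha(\xi)+\eta(H\alpha(\xi)).$$
Comparing second components gives $|z'|\leq2+\varepsilon'+5\varepsilon<3$. This proves (b).

Finally, $\varphi'$ is injective on $D_{15/4}\times\Delta$ and on $\{|z|>2\}\times\Delta$. A failure of injectivity would thus involve a point $\xi_1$ with $|z_1|\leq2$ and a point $\xi_2$ with $|z_2|\geq15/4$. Then $\varphi'(\xi_1)=\psi'(\beta(\xi_2))$, which contradicts (b).
\end{proof}

\subsection{The limit map}

\begin{proof}[Proof of Theorem~\ref{thm:engulf}]
We will fix a large integer $d$ and then a small number $\varepsilon_0$, both depending only on $n$. Put
$$\Lambda_k=d^{4\cdot2^k}\quad(k\geq0),\qquad\kappa_0=5^{-2n}/8.$$

\step{Step 1: normalize the cylinder and iterate.}

Replace $\varphi$ and $\psi$ by $\varphi(\lambda z,w/2)$ and $\psi(\lambda z,w/2)$ with $\lambda$ large. Then $\varphi$ is \'etale on $\CC\times\Delta_2$, the end $\psi$ is defined on $V_1$, and $|\eta|\leq\varepsilon_0/|z|$ on $\{|z|>1\}\times\Delta_2$. By Lemma~\ref{lem:pert}, $\id+\eta$ is injective and \'etale on $\{|z|>2\}\times\Delta$. It suffices to cover $\varphi(P_{\kappa_0/2})$, since the theorem then holds with $\kappa=\kappa_0/4$ once $\lambda\kappa_0/2\geq r$.

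Let $Y$ be the disjoint union of $\CC\times\Delta$ and $V_1$, with each $\xi\in\{|z|>2\}\times\Delta$ identified with $\xi+\eta(\xi)$. The inclusions $\varphi_0,\psi_0$ of the two pieces form a normalized cylinder of size $\varepsilon_0$. There is an \'etale map $\pi:Y\to X$ with $\pi\circ\varphi_0=\varphi$ and $\pi\circ\psi_0=\psi$.

Let $H_k$ be the map \eqref{eq:H} with $\Lambda=\Lambda_k$. Assume $d\geq C_0$, so that $C_0d\leq\Lambda_0^{1/2}$. Lemma~\ref{lem:step} gives normalized cylinders $(\varphi_k,\psi_k)$ of size $\varepsilon_k$, with
\begin{equation}\label{eq:rec}
\varepsilon_{k+1}\leq\frac{\Lambda_0^{1/2}}{\Lambda_k}\,\varepsilon_k,\qquad
\varphi_{k+1}=\varphi_k\circ H_k\circ\alpha_k\ \text{ on }D_3\times\Delta,\qquad|\alpha_k-\id|\leq\varepsilon_{k+1}.
\end{equation}

\step{Step 2: estimate the changes of coordinates.}

Let $L_k$ be the linear part of $H_k$, and put $M_0=\id$ and $M_k=L_0\cdots L_{k-1}$. The matrix $M_k$ has one nonzero entry in each row and column. Each such entry is a product of $k$ factors, one for each $i<k$. The factor is $\Lambda_i/2$ when $i$ lies in a certain residue class modulo $n$, and $1/5$ otherwise. Set
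$$\lambda_k=1\quad(k<n),\qquad\lambda_k=\Lambda_{k-n}^{1/2}\quad(k\geq n),\qquad R_k=\kappa_0\lambda_k.$$
For large $d$, any $n$ consecutive factors have product at least $1$. The last $n$ factors have product at least $5^{1-n}\Lambda_{k-n}/2$. It follows that
\begin{equation}\label{eq:entries}
5^{-2n}\lambda_k^2\leq(\text{each nonzero entry of }M_k)\leq\Lambda_k.
\end{equation}
In particular $|M_k^{-1}\xi|<1/(4\lambda_k)$ for $\xi\in P_{2R_k}$. We can therefore define
$$J_k=\varphi_k\circ M_k^{-1}\ \text{ on }P_{2R_k},\qquad g_k=M_k\circ H_k\circ\alpha_k\circ M_{k+1}^{-1}\ \text{ on }P_{2R_{k+1}}.$$
By \eqref{eq:rec}, $J_{k+1}(\xi)=J_k(g_k(\xi))$ whenever $g_k(\xi)\in P_{2R_k}$. With $\zeta=M_{k+1}^{-1}\xi$ we have
\begin{equation}\label{eq:gk}
g_k(\xi)-\xi=M_{k+1}\big(\alpha_k(\zeta)-\zeta\big)+M_k(H_k-L_k)\big(\alpha_k(\zeta)\big).
\end{equation}

We start with the second term. Since $\varepsilon_{k+1}\leq\varepsilon_0\Lambda_k^{-1/2}\leq1/(4\lambda_{k+1})$, we have $|\alpha_k(\zeta)|\leq1/(2\lambda_{k+1})$. By \eqref{eq:entries} the term is at most $\Lambda_k^2(2\lambda_{k+1})^{-d}$. For $k\leq n-2$ this is a fixed power of $d$ times $2^{-d}$. For $k\geq n-1$ it equals $2^{-d}\lambda_{k+1}^{2^{n+1}-d}$. Fix $d$ so large that the sum of these bounds over all $k$ is at most $\kappa_0/20$.

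For the first term, \eqref{eq:rec} gives
$$\varepsilon_{k+1}\leq\varepsilon_0\Lambda_0^{(k+1)/2}\prod_{i\leq k}\Lambda_i^{-1}.$$
Because $n\geq2$, no entry of $M_{k+1}$ contains both $\Lambda_k/2$ and $\Lambda_{k-1}/2$ as factors. Hence the first term is at most $\varepsilon_0\Lambda_0^{1/2}$ for $k=0$, and at most $\varepsilon_0\Lambda_0^{(k+1)/2}/\Lambda_{k-1}$ for $k\geq1$. These bounds are summable. Fix $\varepsilon_0\leq\varepsilon_*$ so small that their sum is at most $\kappa_0/20$. Then
\begin{equation}\label{eq:sum}
\sum_{k\geq0}\delta_k\leq\kappa_0/10,\qquad\text{where }\delta_k=\sup_{P_{2R_{k+1}}}|g_k-\id|.
\end{equation}

\step{Step 3: pass to the limit.}

By \eqref{eq:sum}, the composition $h_{k,l}=g_k\circ\dots\circ g_{l-1}$ is defined on $P_{7R_k/4}$ for all $l>k$, and $|h_{k,l}-\id|\leq\kappa_0/10\leq R_k/10$. By Cauchy's estimate it is $2$-Lipschitz on $P_{8R_k/5}$. Hence $|h_{k,l+1}-h_{k,l}|\leq2\delta_l$ on $P_{3R_k/2}$. So $h_{k,l}$ converges there to a holomorphic map $h_k$ with $|h_k-\id|\leq\kappa_0/10$.

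By Lemma~\ref{lem:pert}, $h_k$ is injective and \'etale on $P_{R_k}$. Moreover $h_k=g_k\circ h_{k+1}$ on $P_{R_k}$. Since $R_k\to\infty$, the formulas
$$J=J_k\circ h_k\quad\text{on }P_{R_k}$$
define an injective \'etale map $J:\CC^n\to Y$. Put $F=\pi\circ J$. Lemma~\ref{lem:pert} also gives $h_0(P_{\kappa_0})\supset P_{\kappa_0/2}$. Therefore $F(\CC^n)\supset\varphi(P_{\kappa_0/2})$.

\step{Step 4: bound the valence.}

The sets $\varphi_k(\CC\times\Delta)\cup\psi_k(V_1)$ decrease with $k$. By \eqref{eq:Hmaps}, for $k\geq1$ they lie in
$$Y'=U_1\cup U_2,\qquad U_1=\varphi_0(D_{12}\times\Delta),\quad U_2=\psi_0(V_{10}).$$
So $J(\CC^n)\subset Y'$. The map $\pi$ has finite valence on $U_2$ by assumption. It has finite valence on $U_1$ because $\varphi$ is \'etale near the compact closure of $D_{12}\times\Delta$. As $J$ is injective, $F$ has finite valence.

\step{Step 5: bound the growth.}

Let $u_0$ be a function on $V_1$ showing that $\psi$ has logarithmic type $N$. Put
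$$u_1=B\|\xi\|^2\ \text{ on }D_{12}\times\Delta,\qquad u_2=u_0+A\log(|z|/7)\ \text{ on }V_1.$$
Choose $B$ so that $\ddbar u_1\geq\varphi^*\omega$. Then choose $A$ so large that $u_2\circ(\id+\eta)<u_1$ for $3<|z|<4$, and $u_2\circ(\id+\eta)>u_1$ for $9<|z|<12$. Define a function $u$ on $Y'$ as follows. On $U_2$ it is $u_2$. On $U_1$ it is $u_1$ for $|z|<4$, and $\max\{u_1,u_2\circ(\id+\eta)\}$ for $3<|z|<12$. These definitions agree on overlaps, and $u$ is continuous with $\ddbar u\geq\pi^*\omega$.

For $S\geq4$ let
$$Y_k(S)=\varphi_k(\overline{D_S}\times\Delta)\cup\psi_k(V_1\cap\{|z|\leq S\}).$$
Then $u\leq C(\log S)^N$ on $Y'\cap Y_0(S)$. By \eqref{eq:glue} and \eqref{eq:H},
$$Y_{k+1}(S)\subset Y_k\big(\Lambda_k(2S)^d\big).$$
Since $J(P_{R_k})\subset Y_k(4)$, we obtain $J(P_{R_k})\subset Y_0(S_k)$ with
$$\log S_k=d^k\log4+\sum_{i<k}d^i(d\log2+\log\Lambda_i)\leq C(2d)^k.$$
On the other hand, $\log R_{k-1}\geq c\,2^k$ for large $k$, with $c>0$. Hence
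$$u(J(\xi))\leq C\big(\log(3+|\xi|)\big)^{\nu N},\qquad\nu=\log_2(2d).$$
Since $\ddbar(u\circ J)\geq F^*\omega$, the map $F$ has logarithmic type $\nu N$.
\end{proof}

\section{Cylinders around very free curves}\label{sec:curve}

Let $f:\PP^1\to X$ be a very free immersion. Its normal bundle is a quotient of $f^*TX$, so it splits as
$$f^*TX/T\PP^1=\bigoplus_{j=1}^{n-1}\mathcal O(m_j),\qquad m_j\geq1.$$
Let $\sigma_j$ be a section of the $j$-th summand whose only zero is at $\infty$, and put $t=1/z$. The sections $\sigma_j$ form a frame of the normal bundle over $\CC$, and the sections $t^{-m_j}\sigma_j$ form a frame near $\infty$.

A germ of a biholomorphic map $\Theta:(\CC\times\CC^{n-1},0)\to(X,f(\infty))$ is \emph{adapted} to $f$ if
$$\Theta(t,0)=f(1/t)\quad\text{and}\quad\frac{\partial\Theta}{\partial v_j}(t,0)\ \text{ represents }\ t^{-m_j}\sigma_j\ \text{ for all }j.$$
Such germs clearly exist.

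\begin{proposition}\label{prop:cyl}
Let $\Theta$ be adapted to $f$. After replacing $f(z)$ by $f(\lambda z)$ and $\Theta(t,v)$ by $\Theta(t/\lambda,v)$ for a large $\lambda$, there are $\delta>0$ and a cylinder $(\varphi,\psi)$ with $\varphi(z,0)=f(z)$ and
\begin{equation}\label{eq:end}
\psi(z,w)=\Theta\big(z^{-1},\,\delta w_1z^{-m_1},\dots,\delta w_{n-1}z^{-m_{n-1}}\big)\quad\text{on }V_1.
\end{equation}
The end $\psi$ is injective and has logarithmic type $1$.
\end{proposition}
\begin{proof}
The rescaled germ is adapted to the rescaled curve, once the $\sigma_j$ are multiplied by constants. We may thus assume that $\Theta$ is defined and injective near $\overline{D_1}\times\overline{\Delta_{\delta_0}}$ for some $\delta_0>0$. Let $\psi^0$ be given by \eqref{eq:end} with $\delta=1$. It is injective and \'etale on $\{|z|>1,\ |w|<\delta_0|z|\}$, since $m_j\geq1$.

The graph of $f$ over $D_6$ is a Stein submanifold of $D_6\times X$ with normal bundle $f^*TX$. By Siu's theorem \cite{Siu76}, it has a neighbourhood biholomorphic to a neighbourhood of the zero section of this bundle, by a map inducing the identity on the normal bundle. Lift the $\sigma_j$ to $f^*TX$ over $D_6$, apply this map to $\sum_jw_j\sigma_j(z)$, and project to $X$. For small $\delta_1$ we get an \'etale map $\varphi^0:D_5\times\Delta_{\delta_1}\to X$ such that $\varphi^0(z,0)=f(z)$ and $\partial\varphi^0/\partial w_j(z,0)$ represents $\sigma_j$.

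The map $\psi^0$ has the same two properties for $|z|>1$. Hence, for $3/2\leq|z|\leq9/2$ and small $w$,
$$(\psi^0)^{-1}\circ\varphi^0(z,w)=\big(z+O(|w|),\ w+O(|w|^2)\big).$$
So the transition map between $\varphi^0(z,\delta w)$ and $\psi(z,w)=\psi^0(z,\delta w)$ is $\id+O(\delta)$ on $\{3/2<|z|<9/2\}\times\Delta_{3/2}$, and it is the identity on $\{w=0\}$. For small $\delta$, gluing these two maps gives $\varphi$. Parts (2) and (4) of Lemma~\ref{lem:split} show that $(\varphi,\psi)$ is a cylinder with $\varphi(z,0)=f(z)$.

Finally, a large multiple of $\|\Theta^{-1}\circ\psi\|^2$ is a bounded function $u$ with $\ddbar u\geq\psi^*\omega$.
\end{proof}

\section{Joining cylinders}\label{sec:join}

A single cylinder from Proposition~\ref{prop:cyl} covers only a thin neighbourhood of a curve. We now join finitely many of them into one. Since all gluing errors can be made arbitrarily small, each keeps a fixed proportion of its base.

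\begin{theorem}[=Theorem~\ref{thm:general}]\label{thm:general'}
Let $X$ be a complex manifold of dimension $n\geq2$ in which any two distinct points lie on a very free curve, and let $K\subset X$ be compact. There is an \'etale map $F:\CC^n\to X$ of finite valence and logarithmic type $\nu^2$ whose image contains $K$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:curve}, Proposition~\ref{prop:cyl} and Theorem~\ref{thm:engulf}, there is an \'etale map $F_0:\CC^n\to X$ of finite valence and logarithmic type $\nu$. Denote the coordinates on its source by $(x,y)=(x,y_1,\dots,y_{n-1})$. We also write a point as $[s,y_1]$, where
$$s=(s_1,\dots,s_{n-1})=(x,y_2,\dots,y_{n-1}).$$
Let $e_1=(1,0,\dots,0)\in\CC^{n-1}$.

\step{Step 1: cover $K$ by cylinders that end in the chart $F_0$.}

Choose pairwise distinct numbers $b_p\in\CC$, one for each $p\in K$. Since $F_0$ has finite fibres, there is a point $q_p$ on the hyperplane $\{y_1=b_p\}$ with $F_0(q_p)\neq p$. Lemma~\ref{lem:curve} gives a very free immersion $f_p$ with $f_p(0)=p$ and $f_p(\infty)=F_0(q_p)$, whose local lift through $q_p$ is transverse to this hyperplane.

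This lift is a graph $s=G_p(y_1)$, and $y_1=y_1(t)$ is a local coordinate on it. The $s$-directions are identified with its normal bundle. The frame $(t^{-m_j}\sigma_j)$ thus becomes an invertible holomorphic matrix $E_p(y_1)$, and
\begin{equation}\label{eq:Theta}
\Theta_p(t,v)=F_0\big[G_p(y_1(t))+E_p(y_1(t))v,\ y_1(t)\big]
\end{equation}
is adapted to $f_p$. Proposition~\ref{prop:cyl} gives a cylinder $(\varphi_p,\psi_p)$ with $\varphi_p(0,0)=p$. By compactness, finitely many of these cylinders, which we number $i=1,\dots,m$, satisfy
\begin{equation}\label{eq:cover}
K\subset\bigcup_{i=1}^m\varphi_i(P_{\kappa/12}).
\end{equation}
Let $m_{ij}$ be the degrees of the summands of the normal bundle of $f_i$.

\step{Step 2: straighten the ends.}

Let $L\geq10$ be a large number, to be fixed in Step 5, and put $x_i=iL$. Take $M>\max_{i,j}m_{ij}$. There are a polynomial matrix $E(y_1)$ of determinant $1$ and a polynomial vector $G(y_1)$ such that, modulo $(y_1-b_i)^M$ for every $i$,
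$$E\equiv E_i\cdot\diag(1/\det E_i,1,\dots,1),\qquad G+x_iEe_1\equiv G_i.$$
Indeed, $\CC[y_1]/\prod_i(y_1-b_i)^M$ is a product of local rings. Its special linear group is therefore generated by elementary matrices, and these lift to $\CC[y_1]$. This gives $E$, and Hermite interpolation gives $G$. Define
$$F_1[s,y_1]=F_0[G(y_1)+E(y_1)s,\ y_1].$$
This is $F_0$ composed with a polynomial automorphism. So $F_1$ is \'etale, of finite valence and of logarithmic type $\nu$.

For large $|z|$ we have $\varphi_i=\psi_i\circ(\id+O(1/z))$. By \eqref{eq:end} and \eqref{eq:Theta} we can write $\varphi_i=F_1\circ\Phi_i$ there. With $t=1/z$ and $\tau=y_1-b_i$, the components of $\Phi_i(z,w)$ satisfy
\begin{equation}\label{eq:normal}
\begin{aligned}
\tau&=c_it\,(1+O(t)),\\
x-x_i&=\tau^{m_{i1}}\big(c_{i1}w_1+O(t)\big),\\
y_j&=\tau^{m_{ij}}\big(c_{ij}w_j+O(t)\big)\qquad(2\leq j\leq n-1),
\end{aligned}
\end{equation}
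uniformly in $w$, with nonzero constants $c_i$ and $c_{ij}$. The map $\Phi_i$ is \'etale. By Lemma~\ref{lem:pert} it is injective on $\{|z|>R\}\times\Delta_{7/8}$ for some large $R$, and we may assume $\tau\neq0$ there.

\step{Step 3: turn the ends towards the $x$-direction.}

Fix $i$. For $\varepsilon\in\CC^*$ consider the automorphism
$$\Sigma_\varepsilon(x,y)=\Big(x+\frac{\varepsilon}{y_1-b_i},\ y\Big)$$
of $\{y_1\neq b_i\}$. It tends to the identity on compact sets as $\varepsilon\to0$. Hence, on $\{3R/2<|z|<9R/2\}\times\Delta_{3/4}$, the map $(\Sigma_\varepsilon\circ\Phi_i)^{-1}\circ\Phi_i$ is defined for small $\varepsilon$ and equals $\id+O(\varepsilon)$.

Glue $\varphi_i$ to $F_1\circ\Sigma_\varepsilon\circ\Phi_i$, using the coordinates $(z/R,2w)$. We get an \'etale map $\varphi_i^\varepsilon:\CC\times\Delta_{1/2}\to X$. For small $\varepsilon$, Lemma~\ref{lem:pert}(2) gives
\begin{equation}\label{eq:cover2}
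\varphi_i^\varepsilon(P_{\kappa/6})\supset\varphi_i(P_{\kappa/12}).
\end{equation}
For $|z|>2R$ we have $\varphi_i^\varepsilon=F_1\circ\Sigma_\varepsilon\circ\Phi_i\circ\beta$, where $\beta=\id+O(\varepsilon/z)$. So $\Phi_i\circ\beta$ still satisfies \eqref{eq:normal}, with error terms that are uniform in $\varepsilon$.

\step{Step 4: write the turned ends as graphs.}

Rescale the variable $z$ by setting
$$\chi_i(\zeta,w)=\varphi_i^\varepsilon\big(c_i(\zeta-x_i)/\varepsilon,\ w\big),\qquad|\zeta-x_i|<5,\quad w\in\Delta_{1/2}.$$
On the annulus $3/2<|\zeta-x_i|<9/2$ and for small $\varepsilon$, we have $\chi_i=F_1\circ\Omega_i$, where $\Omega_i$ is $\Sigma_\varepsilon\circ\Phi_i\circ\beta$ expressed in the variables $(\zeta,w)$. Here $t=O(\varepsilon)$.

Let $(x,y)=\Omega_i(\zeta,w)$. By \eqref{eq:normal},
$$\frac\varepsilon\tau=(\zeta-x_i)(1+O(\varepsilon)),\qquad x-x_i=\frac\varepsilon\tau+\mu,\qquad\mu=\tau^{m_{i1}}\big(c_{i1}w_1+O(\varepsilon)\big).$$
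Since $m_{i1}\geq1$, we get $\mu=O(\varepsilon)$ and $x=\zeta+O(\varepsilon)$. Put $\tau_0=\varepsilon/(x-x_i)$. Solving for $\tau$ gives
$$\tau=\frac{\tau_0}{1-\mu/(x-x_i)}=\tau_0+\frac{\tau_0^{m_{i1}+1}}{x-x_i}\big(c_{i1}w_1+O(\varepsilon)\big).$$
Likewise $y_j=\tau_0^{m_{ij}}(c_{ij}w_j+O(\varepsilon))$ for $j\geq2$. Altogether,
\begin{equation}\label{eq:graph}
x=\zeta+O(\varepsilon),\qquad y=\Gamma_i(x)+A_i(x)\big(w+O(\varepsilon)\big),
\end{equation}
where
$$\Gamma_i(x)=\Big(b_i+\frac{\varepsilon}{x-x_i}\Big)e_1,\qquad A_i(x)=\diag\big(c_{ij}\,\varepsilon^{l_{ij}}(x-x_i)^{-k_{ij}}\big)_{1\leq j\leq n-1}.$$
The exponents are $l_{i1}=m_{i1}+1$ and $k_{i1}=m_{i1}+2$, and $l_{ij}=k_{ij}=m_{ij}$ for $j\geq2$. From now on we use a separate parameter $\varepsilon=\varepsilon_i$ for each $i$.

\step{Step 5: construct a common end.}

Define the diagonal matrices
$$A^0(x)=\diag\Big(\prod_{h=1}^m(x-x_h)^{-k_{hj}}\Big)_j,\qquad B_i=\diag\Big(c_{ij}\,\varepsilon_i^{l_{ij}}\prod_{h\neq i}(x_i-x_h)^{k_{hj}}\Big)_j.$$
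For $0<|x-x_i|\leq5$ we have
\begin{equation}\label{eq:AB}
A_i(x)=A^0(x)B_i\big(I+O(1/L)\big).
\end{equation}
The implied constant depends only on $m$ and the exponents $k_{hj}$, which were fixed in Step 1.

Let $\theta=\min\{\theta_m,\kappa/(4C_m)\}$, with $\theta_m$ and $C_m$ from Lemma~\ref{lem:split}. We make three choices, in this order.

First, fix $L$ so that the error in \eqref{eq:AB} has norm at most $\theta/20$. This fixes $F_1$ and all the constants in Steps 2--4.

Second, note that $\det B_i$ is a nonzero constant times a positive power of $\varepsilon_i$. Given $c\in\CC^*$, we can choose the $\varepsilon_i\in\CC^*$ so that $\det B_i=c$ for all $i$, and they tend to $0$ with $c$. Fix $c$ so small that Steps 3 and 4 apply and the errors in \eqref{eq:graph} are at most $\theta/20$.

Third, write the matrices $B_1^{-1}B_i\in SL_{n-1}(\CC)$ as products of elementary matrices, using the same sequence of positions for all $i$. By Runge's theorem, the resulting locally constant entries can be approximated by polynomials on the disjoint discs $|x-x_i|\leq5$. This gives a polynomial matrix $S(x)$ with $\det S=c$ such that $S^{-1}B_i-I$ has norm at most $\theta/20$ on the $i$-th disc. Put $A=A^0S$. By Runge's theorem again, there is a map
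$$\Gamma(x)=\sum_{h=1}^m\frac{\varepsilon_he_1}{x-x_h}+(\text{a polynomial map})$$
such that $|A^{-1}(\Gamma_i-\Gamma)|\leq\theta/20$ for $1\leq|x-x_i|\leq5$ and all $i$.

The rational map
$$\Psi(x,w)=\big(x,\ \Gamma(x)+A(x)w\big)$$
is an automorphism of $(\CC\setminus\{x_1,\dots,x_m\})\times\CC^{n-1}$. This holds however large $\Gamma$ and $A$ may be away from the discs. By \eqref{eq:graph} and \eqref{eq:AB},
$$\Psi^{-1}\circ\Omega_i(\zeta,w)=\Big(x,\ A^{-1}(\Gamma_i-\Gamma)+S^{-1}B_i\big(I+O(1/L)\big)\big(w+O(\varepsilon_i)\big)\Big),$$
where the functions on the right are evaluated at $x=\zeta+O(\varepsilon_i)$. Our choices imply
\begin{equation}\label{eq:close}
|\Psi^{-1}\circ\Omega_i-\id|\leq\theta/3\quad\text{on }\{3/2<|\zeta-x_i|<9/2\}\times\Delta_{1/2}.
\end{equation}

\step{Step 6: glue and apply Theorem~\ref{thm:engulf} again.}

Consider the maps
$$\varphi_{\rm in}(\zeta,w)=\chi_i(\zeta,w/3)\ \text{ for }|\zeta-x_i|<9/2,\qquad\psi^*(\zeta,w)=F_1\big(\Psi(\zeta,w/3)\big).$$
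By \eqref{eq:close}, their transition map on $\{3/2<\varrho<9/2\}\times\Delta_{3/2}$ differs from the identity by at most $\theta$. Gluing them gives an \'etale map $\varphi^*:\CC\times\Delta\to X$. By Lemma~\ref{lem:split}(2), $\varphi^*$ and the restriction of $\psi^*$ to $V_{mL+1}$ form a cylinder. Its end has finite valence and logarithmic type $\nu$, because $\Psi$ is injective and of polynomial growth there.

In this gluing $|\alpha-\id|\leq\kappa/4$. So Lemma~\ref{lem:pert}(2) and \eqref{eq:cover2} give
$$\varphi^*\big(\{|\zeta-x_i|<2\}\times\Delta_\kappa\big)\supset\chi_i\big(\{|\zeta-x_i|<1\}\times\Delta_{\kappa/6}\big)\supset\varphi_i^{\varepsilon_i}(P_{\kappa/6})\supset\varphi_i(P_{\kappa/12}).$$
In the middle inclusion we used $|\varepsilon_i|\leq|c_i|$, which holds for small $c$. By \eqref{eq:cover}, $K\subset\varphi^*(D_{mL+2}\times\Delta_\kappa)$. Theorem~\ref{thm:engulf}, applied to $(\varphi^*,\psi^*)$ with $r=mL+2$, yields the required map $F$.
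\end{proof}

\begin{theorem}[=Theorem~\ref{thm:main}]\label{thm:main'}
Every rationally connected projective manifold $X$ of dimension $n\geq2$ is the image of an \'etale map $F:\CC^n\to X$ of finite valence with $T_F(r)=O((\log r)^N)$, where $N$ depends only on $n$.
\end{theorem}
\begin{proof}
Any two points of $X$ lie on a very free curve. Apply Theorem~\ref{thm:general'} with $K=X$, and take $N=\nu^2$.
\end{proof}

\begin{theorem}[=Theorem~\ref{thm:equiv}]\label{thm:equiv'}
For a compact connected K\"ahler manifold of dimension $n\geq2$, conditions \textup{(1)--(4)} of Theorem~\ref{thm:equiv} are equivalent. They hold if there is a K\"ahler metric of positive holomorphic sectional curvature.
\end{theorem}
\begin{proof}
The implication (2)$\Rightarrow$(1) is due to Yang \cite{Yan20}, and (1)$\Rightarrow$(2) is \cite[Theorem 1.3]{QSZ26}. Theorem~\ref{thm:main'} gives (1)$\Rightarrow$(3), and (3)$\Rightarrow$(4) is trivial. The implication (4)$\Rightarrow$(1) is \cite[Theorem 1.1]{CW16}. Finally, a K\"ahler metric of positive holomorphic sectional curvature is uniformly RC-positive by \cite[Theorem 5.1]{Yan20}.
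\end{proof}

Since Theorem~\ref{thm:general'} allows noncompact manifolds, the map can also be made to avoid a subvariety of codimension two.

\begin{corollary}
Let $X$ be a rationally connected projective manifold of dimension $n\geq2$, and let $Z\subset X$ be a closed subvariety of codimension at least two. Every compact subset of $X\setminus Z$ lies in the image of an \'etale map $\CC^n\to X\setminus Z$ of finite valence and order zero.
\end{corollary}
\begin{proof}
Given two distinct points of $X\setminus Z$, let $H$ be the manifold of very free curves through them used in the proof of Lemma~\ref{lem:curve}. The evaluation map $H\times\CC^*\to X$ is a submersion. So the preimage of $Z$ has codimension at least two, and a general member of $H$ misses $Z$. Theorem~\ref{thm:general'} therefore applies to $X\setminus Z$ with the metric induced from $X$.
\end{proof}

\end{document}
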